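\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\SSS}{\mathcal S}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Invariant Subspaces of Quasianalytic Beurling Algebras]
{Invariant Subspaces of Quasianalytic Beurling Algebras and Wiener Amalgam Spaces}
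\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all closed ideals of the Beurling algebra $L^1_w(\RR)$ when $w$ is an even, log-concave, quasianalytic weight of subexponential growth which satisfies two mild regularity conditions. Every closed ideal is determined by the common zeros of the Fourier transforms of its elements and by two numbers that measure the decay of these transforms at $\pm\infty$. The same description holds for the invariant subspaces of $L^p_w(\RR)$ and of the associated Wiener amalgam spaces of quasianalytic ultradistributions, and it contains the exact form of Wiener's Tauberian theorem in these spaces. Finally, when $\log w(x)=o(|x|/\log\log|x|)$, we identify the zeros and decay rates that occur.
\end{abstract}

\maketitle

\section{Introduction}

Wiener amalgam spaces describe a function through the size of the pieces into which it is cut by the translates of a window. Early examples appear in Wiener's work on Tauberian theorems \cite{wiener}; the general spaces $W(E,C)$, with local component $E$ and global component $C$, are due to Feichtinger \cite{feich}. Dimovski and Prangoski \cite{DP} extended the construction to local components that may consist of quasianalytic functions only. The model case is $E=\mathcal FL^1_w$, where the weight $w=e^{\omega}$ satisfies $\int\omega(x)(1+x^2)^{-1}dx=\infty$. Such a space contains no cut-off functions, and it is natural to ask how far its elements can still be localised, that is, which closed subspaces are stable under multiplication by windows. After a Fourier transform, this becomes the classical problem of describing the closed ideals of the Beurling algebra $L^1_w(\RR)$.

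When the above integral converges, Wiener's Tauberian theorem remains valid \cite{beurling}: a closed ideal whose Fourier transforms have no common zero is the whole algebra. For quasianalytic weights this fails, because there are ideals attached to the points $\pm\infty$. They were found by Nyman \cite{nyman} and Korenblum \cite{korenblum} for $w(x)=e^{|x|}$, and by Vretblad \cite{vretblad} and Domar \cite{domar83} for general classes of weights. The ideals without common zeros have been classified for analytic weights \cite{korenblum,hedenmalm} and, by Borichev \cite{borichev}, in quasianalytic Fr\'echet algebras of Beurling type; Borichev and Hedenmalm \cite{BH} solved the corresponding completeness problem on the half-line. We know of no earlier description of all closed ideals of $L^1_w(\RR)$ for any quasianalytic weight of subexponential growth, such as $w(x)=e^{|x|/\log(e+|x|)}$.

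The goal of this article is to give such a description. It is an analogue of the Beurling--Rudin theorem for the disc algebra \cite{rudin}. For the weights of Definition \ref{def-adm}, set
$$
\kappa(r)=\frac2\pi\int_0^r\frac{\omega(t)}{1+t^2}\,dt,\qquad
\tau_\pm(f)=\liminf_{\xi\to+\infty}\Big(\kappa\big(\log^+|\hat f(\pm\xi)|^{-1}\big)-\xi\Big).
$$
We prove in Theorem \ref{main} that $h$ belongs to a closed ideal $I$ if and only if $\hat h$ vanishes, with the right multiplicities, at the common zeros of $\hat I$ and $\tau_\pm(h)\geq\inf_{f\in I}\tau_\pm(f)$. No restriction is placed on the zero set. The result holds in a class of translation and modulation invariant Banach spaces that includes $L^p_w(\RR)$, $1\leq p<\infty$, and amalgam spaces with global component $L^p_w$. We work on the line throughout.

Several ingredients are classical. The ideals at infinity are defined through an outer function, as in \cite{domar83}. The analytic continuation of the resolvent to a quotient algebra is the method of Carleman and Gelfand (cf. \cite{domar75}), and truncating the Fourier integral at a point that depends on the spectral parameter is related to the asymptotically holomorphic extensions used in \cite{borichev,BH}. The scale $\kappa$ and the count of zeros by Rolle's theorem go back to Hirschman \cite{hirschman1,hirschman2}. The main difficulty is to reach the endpoint $\tau_\pm(h)=\inf\tau_\pm(f)$ when there are infinitely many zeros, since $h$ can then no longer be moved into the interior by a modulation. We overcome it with a polynomial bound for the resolvent on an ideal at infinity, valid up to the boundary of an explicit cusp (Lemma \ref{lem-cusp}). It rests on an exact inequality for Poisson integrals of concave functions.

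In the last section, we determine which zeros and decay rates occur and we apply the results to the amalgam spaces of \cite{DP}.

\section{Preliminaries}

We write $\mathcal Ff(\xi)=\hat f(\xi)=\int_\RR e^{-ix\xi}f(x)dx$, $T_tf=f(\cdot-t)$, $M_\xi f=e^{i\xi\,\cdot}f$ and $\check f(x)=f(-x)$. This normalisation differs from the one in \cite{DP} by a harmless dilation. The letter $g$ always stands for the Gaussian with $\hat g(\xi)=e^{-\xi^2}$, and $C$ for constants that may change from line to line.

We write $z=x+iy$ and denote by $H^p$ the Hardy space of the upper half-plane $\CC_+$, identified with a closed subspace of $L^p(\RR)$ (weak-$*$ closed if $p=\infty$). We use the following standard facts \cite{garnett,koosis}. If $u\in L^p(\RR)$ and $(x+i)^{-N}u\in H^q$ for some $N\in\NN$ and $q$, then $u\in H^p$. If $u\in H^\infty\setminus\{0\}$, then $\int\log|u(x)|(1+x^2)^{-1}dx>-\infty$. A Blaschke product $B$ satisfies $\limsup_{y\to\infty}y^{-1}\log|B(iy)|=0$. We also need the Phragm\'en--Lindel\"of principle in the following form.
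\begin{itemize}
\item[(PL)] Let $F$ be holomorphic in $\CC_+$, or in $\CC_+\cap\{|z|>r_0\}$, and let $|F|$ extend continuously to the boundary, where $|F|\leq C$. If $\log^+|F|=o(r_j)$ uniformly on the semicircles $|z|=r_j$ for some sequence $r_j\to\infty$, then $|F|\leq C$.
\end{itemize}

\begin{definition}\label{def-adm}
A weight $w(x)=e^{\omega(|x|)}$ is \textit{admissible} if $\omega\in\mathcal C^1([0,\infty))$, $\omega(0)=0$ and
\begin{itemize}
\item[$(\omega.1)$] $\omega'$ is non-increasing and $\omega'(t)\to0$ as $t\to\infty$;
\item[$(\omega.2)$] $t\omega'(t)$ is non-decreasing;
\item[$(\omega.3)$] $(\omega(t)-t\omega'(t))/\log t\to\infty$ as $t\to\infty$;
\item[$(\omega.4)$] $\int_1^\infty\omega(t)t^{-2}dt=\infty$.
\end{itemize}
\end{definition}

Condition $(\omega.2)$ says that $\omega(e^s)$ is convex, as is usual in the theory of ultradistributions, and $(\omega.3)$ will make $L^p_w(\RR)$ an algebra. It is enough to have the conditions for $t\geq t_0$: after subtracting a constant, one can extend $\omega$ linearly to $[0,t_0]$, which replaces $w$ by an equivalent weight. Examples are $t/\log^\sigma t$ with $0<\sigma\leq1$, $t/(\log t\log\log t)$ and $t/\log\log t$.

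From now on $w$ is admissible. For $r>0$, set
$$
\eps(r):=\omega(r)/r,\qquad\psi(r):=\omega(r)-r\omega'(r),\qquad\delta_r:=\omega'(r)+1/r,
$$
and extend $\omega$ and $\psi$ to $\RR$ as even functions. Then $\eps$ decreases to $0$, $\psi$ is non-decreasing on $[0,\infty)$, $0\leq\psi\leq\omega$, $\omega'(r)\leq\eps(r)$ and $r\omega'(r)\to\infty$. By $(\omega.1)$ and $(\omega.2)$, $\omega'$ is locally Lipschitz on $(0,\infty)$ and $0\leq-\omega''(t)\leq\omega'(t)/t$ there. Concavity gives
\begin{align}
&\omega(t)\leq\psi(r)+|t|\omega'(r),&&t\in\RR,\ r>0,\label{tangent}\\
&\omega(s+t)\leq\omega(s)+\omega(t)-\psi(s),&&|s|\leq|t|,\label{subadd}\\
&w(s)e^{\delta_r(t-s)}\leq e\,w(t),&&0\leq s\leq t\leq r.\label{mono}
\end{align}
For $s\geq0$, put $\mu_s:=\sup_{t\geq1}t^s/w(t)$. If $r\geq1$ and $s\leq r\omega'(r)$, then by $(\omega.2)$ the supremum is attained in $[1,r]$; it is attained at $r$ when $s=r\omega'(r)$. Hence
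\begin{equation}\label{moments}
\mu_s\leq r^{s-s'}\mu_{s'},\quad\mu_s\leq r^s\quad(0\leq s'\leq s\leq r\omega'(r)),\qquad\mu_{\lfloor r\omega'(r)\rfloor}\leq r^{\lfloor r\omega'(r)\rfloor+1}/w(r).
\end{equation}

The function $\kappa$ from the introduction is an increasing bijection of $[0,\infty]$ which satisfies
\begin{equation}\label{kappa}
0\leq\kappa(Nr)-\kappa(r)\leq\eps(r)\log N,\qquad N\geq1,\ r>0.
\end{equation}
In particular, $\kappa(r)=O(\log r)$ and $\kappa(cr)-\kappa(r)\to0$ for every $c>0$.

\begin{lemma}\label{lem-kappa}
Both $\kappa(r)-\kappa(r\omega'(r))$ and $\kappa(r)-\kappa(\omega(r))$ tend to $0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Let $s:=r\omega'(r)$. For large $r$ we have $s\leq\omega(r)\leq r$. For $s\leq t\leq r$, we have $\omega(t)\leq\eps(s)t$ and, by $(\omega.2)$, $\omega(t)\leq\omega(s)+s\log(t/s)$. Thus
$$
0\leq\kappa(r)-\kappa(s)\leq\int_1^\infty\min\{\eps(s)u,\ \eps(s)+\log u\}\,\frac{du}{u^2},
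$$
and the right-hand side tends to $0$ by dominated convergence.
\end{proof}

We denote by $A^p$ the space $L^p_w(\RR)$ when $1\leq p<\infty$, and the space $\mathcal C_{w,0}(\RR)=\{f\,|\,fw\in\mathcal C_0(\RR)\}$ when $p=\infty$. We write $\|f\|:=\|fw\|_{L^p}$, so that $\|T_tf\|\leq w(t)\|f\|$. If $f\in A^p$, then $f*g\in A^p$ and all derivatives of $f*g$ are $O(1/w)$. By $(\omega.3)$ and H\"older's inequality,
\begin{equation}\label{tails}
\int_{|x|\geq r}|x|^m|f(x)|dx\leq C_m\|f\|e^{-\omega(r)/2},\qquad m\in\NN,\ r\geq0.
\end{equation}
Hence $\hat f$ is smooth. We denote by $\ord_\xi\hat f$ its order of vanishing at $\xi\in\RR$.

\begin{lemma}\label{lem-alg}
${}$
\begin{itemize}
\item[$(i)$] If $f_1,f_2\in L^p_w(\RR)$, $1\leq p\leq\infty$, vanish on $(-r,r)$, where $r\geq0$, then $\|f_1*f_2\|\leq Ce^{-\psi(r)/2}\|f_1\|\|f_2\|$. In particular, $A^p$ is a convolution algebra.
\item[$(ii)$] If $f\in A^p\setminus\{0\}$, then all zeros of $\hat f$ have finite order, and hence are isolated.
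\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{subadd},
$$
w|f_1*f_2|\leq(|f_1|we^{-\psi})*(|f_2|w)+(|f_1|w)*(|f_2|we^{-\psi}).
$$
Since $e^{-\psi/2}\in L^1\cap L^\infty$, we have $\|f_jwe^{-\psi}\|_{L^1}\leq Ce^{-\psi(r)/2}\|f_j\|$, and $(i)$ follows from Young's inequality. For $(ii)$, note that $\|\hat f^{(m)}\|_{L^\infty}\leq C\|f\|\mu_{m+2}$ and that, by \eqref{moments}, $\sup_mr^m/\mu_{m+2}\geq w(r)/r^3$ for large $r$. The claim follows from $(\omega.4)$ and the Denjoy--Carleman theorem in Ostrowski's form \cite[Chapter IV]{koosis}.
\end{proof}

\subsection{Translation-Modulation Invariant Banach Spaces}

Let $\SSS_0:=\SSS^{(p!)}_{(p!)}(\RR)$ be the Gelfand--Shilov space of Beurling type; it contains all Gaussians. By a \textit{TMIB space} we mean a Banach space $X$ with continuous and dense inclusions $\SSS_0\subseteq X\subseteq\SSS_0'$ on which $T_t$ and $M_t$ act with norms at most $Ce^{C|t|}$. All TMIB spaces of ultradistributions on $\RR$ considered in \cite{DP} are of this kind \cite[Remark 3.9]{DP}, and so is $A^p$. Translations are strongly continuous on $X$, and $f*g=\int g(t)T_tf\,dt$ as a Bochner integral \cite{DPPV}.

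An \textit{invariant subspace} will always mean a closed translation invariant subspace. Since the compactly supported continuous functions are dense in $A^p$, the invariant subspaces of $A^p$ are its closed ideals.

\begin{lemma}\label{lem-gauss}
Let $I$ be an invariant subspace of a TMIB space $X$ and let $f\in X$. Then $f\in I$ if and only if $f*g\in I$.
\end{lemma}

\begin{proof}
The direct implication is clear. Let $f*g\in I$, let $\ell\in X'$ vanish on $I$ and put $k(t):=\ell(T_tf)$. Then $k$ is continuous, $|k(t)|\leq Ce^{C|t|}$ and $k*g=0$. This says that the two-sided Laplace transform of $kg$ vanishes on $\RR$. Hence $k=0$, and $f\in I$ by the Hahn--Banach theorem.
\end{proof}

\begin{definition}
A TMIB space $X$ is \textit{of type $(p,w)$}, $1\leq p\leq\infty$, if $f\mapsto f*g$ maps $X$ into $A^p$ and $A^p$ into $X$ continuously.
\end{definition}

Clearly $A^p$ is of type $(p,w)$; further examples are given in Proposition \ref{prop-amalgam}. If $f$ belongs to such a space, then $\hat f=e^{\xi^2}\widehat{f*g}$ is a smooth function. When $f\neq0$, it has only zeros of finite order, by Lemmas \ref{lem-alg} and \ref{lem-gauss}.

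\section{Invariant subspaces}

\subsection{The orders of vanishing at infinity}

\begin{definition}
Let $X$ be of type $(p,w)$. The \textit{orders of vanishing at $\pm\infty$} of $f\in X$ are
$$
\tau_\pm(f):=\liminf_{\xi\to+\infty}\Big(\kappa\big(\log^+|\hat f(\pm\xi)|^{-1}\big)-\xi\Big)\in[-\infty,\infty].
$$
\end{definition}

\begin{remark}\label{rem-tau}
Clearly, $\tau_-(f)=\tau_+(\check f)$ and $\tau_+(M_{-b}f)=\tau_+(f)+b$. If $\tau_+(f)>-\infty$, then $\xi^{-2}\log|\hat f(\xi)|^{-1}\to\infty$ as $\xi\to+\infty$, because $\kappa(r)=O(\log r)$. Hence, by \eqref{kappa}, $\tau_+$ does not change when $|\hat f|$ is multiplied by $e^{O(\xi^2)}$. In particular, $\tau_\pm(f*g)=\tau_\pm(f)$.
\end{remark}

We are going to identify the conditions $\tau_+(f)\geq b$ with Hardy space conditions. For $z\in\CC_+$, define
\begin{align}
\Phi(z)&:=\frac1{\pi i}\int_\RR\omega(t)\Big(\frac1{t-z}-\frac{t+z}{1+t^2}\Big)dt,\label{Phi}\\
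\zeta(z)&:=-i\Phi'(z)=\frac1\pi\int_\RR\omega(t)\Big(\frac1{1+t^2}-\frac1{(t-z)^2}\Big)dt,\label{zeta}\\
P(z)&:=\re\Phi(z)=\frac y\pi\int_\RR\omega(t)\Big(\frac1{|t-z|^2}-\frac1{1+t^2}\Big)dt.\label{P}
\end{align}
The integrals converge since $\omega(t)=O(|t|)$. As $\omega$ is Lipschitz, $\Phi$ is continuous up to the boundary, and $P=\omega$ on $\RR$. Furthermore, $\zeta=-\partial_yP-i\partial_xP$ and $\zeta(-\bar z)=\overline{\zeta(z)}$. An integration by parts shows that
\begin{equation}\label{poisson}
-\im\zeta=\partial_xP\ \text{ is the Poisson integral of the bounded odd function }\omega'.
\end{equation}

\begin{lemma}\label{lem-outer}
The function $\zeta$ is continuous on $\overline{\CC_+}\setminus\{0\}$. For $z\in\overline{\CC_+}$ with $|z|=r\geq1$, the following hold true:
\begin{itemize}
\item[$(i)$] $\zeta(z)=\kappa(r)+O(\eps(r))$ and, if $y>0$, $\zeta'(z)=O(r^{-1}\log(2r/y))$;
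\item[$(ii)$] $P(z)=\omega(r)-y\kappa(r)+O(y\eps(r))$;
\item[$(iii)$] $P(z)\geq\omega(r)+(x-r)\omega'(r)-y\re\zeta(r)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $|t|\geq2r$, the kernel in \eqref{zeta} is $O(r|t|^{-3})$ and $\omega(t)\leq\eps(r)|t|$, so this range contributes $O(\eps(r))$. On $|t|\leq2r$, the first term of the kernel contributes $\kappa(2r)=\kappa(r)+O(\eps(r))$. The second term contributes $O(\eps(r))$ on $|t|\leq r/2$. On $r/2\leq|t|\leq2r$, we write $(t-z)^{-2}=-\partial_t^2\log((t-z)/r)$ and integrate by parts twice. There $\omega=O(r\eps(r))$, $\omega'=O(\eps(r))$ and $\omega''=O(\eps(r)/r)$, so we get $O(\eps(r))$ again. The same representation gives the continuity of $\zeta$ and, after differentiation, the bound on $\zeta'$.

By $(i)$, the gradient of $P(z)+y\kappa(r)$ is $O(\eps(r))$ on the semicircle $|z|=r$. We obtain $(ii)$ by integrating it along the arc from the nearer endpoint, whose length is at most $\pi y/2$.

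To prove $(iii)$, set
$$
\mathcal R[U](z):=U(z)-U(r)-(x-r)\partial_xU(r)-y\partial_yU(r).
$$
We must show that $\mathcal R[P](z)\geq0$. Write $\omega(t)=\psi(r)+|t|\omega'(r)-u(t)$. Then $u$ is even, $u\geq0$ by \eqref{tangent}, and $u(t)=O((t-r)^2)$ near $r$. Let $P_1$, $P_{|t|}$ and $P_u$ be the integrals \eqref{P} with $1$, $|t|$ and $u$ in place of $\omega$. We have $P_1=1-y$ and $P_{|t|}=x-\frac2\pi\im(z\log z)$. Hence $\mathcal R[P_1]=0$ and, for $z=re^{i\theta}$ with $0\leq\theta\leq\pi$,
$$
\mathcal R[P_{|t|}](z)=\frac{2r}\pi(\sin\theta-\theta\cos\theta)\geq0.
$$
Since $u(r)=u'(r)=0$, we also have, for $y>0$,
$$
\mathcal R[P_u](z)=\frac y\pi\int_0^\infty u(t)\Big(\frac1{|t-z|^2}+\frac1{|t+z|^2}-\frac1{(t-r)^2}-\frac1{(t+r)^2}\Big)dt.
$$
The sum of the first two fractions equals $2(t^2+r^2)/((t^2+r^2)^2-4t^2x^2)$, which is largest when $x^2=r^2$. Thus $\mathcal R[P_u](z)\leq0$, and $(iii)$ follows.
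\end{proof}

For $b\in\RR$, we define
$$
J_b:=\{f\in A^p\,|\,\check f(x)e^{\Phi(x)-ibx}\in H^p\}=M_{-b}J_0.
$$
This is a closed subspace of $A^p$. It is invariant, since \eqref{poisson} implies that $e^{\Phi(z)-\Phi(z+t)}\in H^\infty$ for every $t\in\RR$. The spaces $J_b$ decrease as $b$ increases, $\bigcap_{b'<b}J_{b'}=J_b$ and $\bigcap_{b\in\RR}J_b=\{0\}$.

\begin{lemma}\label{lem-limit}
Let $f\in A^p$ with $\hat f\in L^1(\RR)$. Let $b\in\RR$, $\xi_j\to\infty$ and $\kappa(s_j)\geq\xi_j+b$. Assume that the functions $f_j(x):=\frac1{2\pi}\int_{-\infty}^{\xi_j}\hat f(\xi)e^{ix\xi}d\xi$ satisfy
$$
|f_j(x)|\leq C(1+|x|)^Ne^{-\min\{\omega(x),s_j\}},\qquad x\in\RR,
$$
with $C>0$ and $N\in\NN$ independent of $j$. Then $f\in J_b$.
\end{lemma}

\begin{proof}
Define $\Phi_j$ by \eqref{Phi} with $\omega_j:=\min\{\omega,s_j\}$ in place of $\omega$. Then $\re\Phi_j$ is the Poisson integral of $\omega_j$ minus $\kappa_jy$, where $\kappa_j:=\frac2\pi\int_0^\infty\omega_j(t)(1+t^2)^{-1}dt$. For large $j$ we have $\omega(s_j)\leq s_j$, and thus $\kappa_j\geq\kappa(s_j)\geq\xi_j+b$. The functions $\check f_j(x)e^{i\xi_jx}$, $e^{\Phi_j(x)-i\kappa_jx}$ and $e^{i(\kappa_j-\xi_j-b)x}$ belong to $H^\infty$. Therefore
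$$
(x+i)^{-N}\check f_j(x)e^{\Phi_j(x)-ibx}\in H^\infty,
$$
with norms bounded independently of $j$. These functions converge almost everywhere on $\RR$ to $(x+i)^{-N}\check f(x)e^{\Phi(x)-ibx}$, which consequently belongs to $H^\infty$. Since $\check fe^\Phi\in L^p(\RR)$, we conclude that $f\in J_b$.
\end{proof}

\begin{proposition}\label{prop-hardy}
For every $b\in\RR$, $J_b=\{f\in A^p\,|\,\tau_+(f)\geq b\}$. In particular, $\tau_\pm(f)<\infty$ when $f\neq0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-gauss} and Remark \ref{rem-tau}, we may assume that $b=0$ and that $f=f_0*g$ with $f_0\in A^p$.

Let $f\in J_0$. Then $\gamma:=\check fe^\Phi$ is bounded and continuous on $\overline{\CC_+}$. In the integral $\hat f(\xi)=\int\gamma(x)e^{i\xi x-\Phi(x)}dx$, we replace $[-r,r]$ by the upper semicircle. Fix $c>0$ and choose $r$ so that $\kappa(r)=\xi-c$. For large $\xi$, Lemma \ref{lem-outer} $(ii)$ and \eqref{tails} give
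$$
|\hat f(\xi)|\leq Cre^{-\omega(r)}+Ce^{-\omega(r)/2}\leq e^{-\omega(r)/3}.
$$
By Lemma \ref{lem-kappa}, $\tau_+(f)\geq-c$, and $c>0$ is arbitrary.

Conversely, let $\tau_+(f)\geq0$ and $b'<0$. Put $\xi_j:=j$ and define $s_j$ by $\kappa(s_j)=j+b'$. For large $j$, we have $|\hat f_0|\leq e^{-s_j}$ on $[j,\infty)$. In the notation of Lemma \ref{lem-limit}, this yields $|f_j(x)|\leq|f(x)|+Ce^{-s_j}\leq Ce^{-\min\{\omega(x),s_j\}}$. Hence $f\in J_{b'}$ for all $b'<0$, and so $f\in J_0$.
\end{proof}

\subsection{The main results}

By a \textit{divisor} we mean a function $d:\RR\to\NN$ which vanishes outside a closed discrete set. Let $X$ be of type $(p,w)$. Given a divisor $d$ and $a_+,a_-\in[-\infty,\infty)$, set
$$
X(d,a_+,a_-):=\{f\in X\,|\,\ord_\xi\hat f\geq d(\xi)\text{ for all }\xi\in\RR,\ \tau_+(f)\geq a_+,\ \tau_-(f)\geq a_-\}.
$$
This is an invariant subspace, by Proposition \ref{prop-hardy} applied to $f*g$. To a non-zero invariant subspace $I$ of $X$ we attach its \textit{data}
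$$
d_I(\xi):=\min_{f\in I}\ord_\xi\hat f,\qquad a_\pm(I):=\inf_{f\in I}\tau_\pm(f).
$$
By Lemma \ref{lem-alg} and Proposition \ref{prop-hardy}, $d_I$ is a divisor and $a_\pm(I)<\infty$.

\begin{theorem}\label{main}
Let $w$ be an admissible weight and let $X$ be a TMIB space of type $(p,w)$, $1\leq p\leq\infty$; for instance, $X=L^1_w(\RR)$. Every non-zero invariant subspace $I$ of $X$ satisfies
$$
I=X\big(d_I,a_+(I),a_-(I)\big).
$$
\end{theorem}

For the proof of the theorem, we need two resolvent estimates. Let $D:=-i\,d/dx$. For non-real $\lambda$, the resolvent $R_\lambda=(\lambda-D)^{-1}$ on $A^p$ is given by
\begin{equation}\label{resolvent}
R_\lambda=i\int_0^\infty e^{-i\lambda t}T_{-t}\,dt\quad(\im\lambda<0),\qquad R_\lambda=-i\int_{-\infty}^0e^{-i\lambda t}T_{-t}\,dt\quad(\im\lambda>0).
\end{equation}
It multiplies Fourier transforms by $(\lambda-\xi)^{-1}$. It maps every invariant subspace $I$ into itself, and thus induces an operator $\widetilde R_\lambda$ on $A^p/I$. By \eqref{tangent},
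\begin{equation}\label{trivial}
\|R_\lambda\|\leq re^{\psi(r)},\qquad|\im\lambda|\geq\delta_r.
\end{equation}

\begin{lemma}\label{lem-quot}
Let $I$ be a non-zero invariant subspace of $A^p$.
\begin{itemize}
\item[$(i)$] Let $f\in I$ and $f_r:=f\mathbf 1_{[-r,r]}$. For all large $r$, $|\hat f_r(\lambda)|\leq Cr$ in the strip $|\im\lambda|\leq\delta_r$. Moreover, $\|\widetilde R_\lambda\|\leq e^{\psi(r)}$ at every non-real point of this strip where $|\hat f_r(\lambda)|\geq e^{-\psi(r)/5}$.
\item[$(ii)$] Let $h\in A^p$ satisfy $\ord_\xi\hat h\geq d_I(\xi)$ for all $\xi\in\RR$, and let $\ell\in(A^p)'$ vanish on $I$. Then $\lambda\mapsto\ell(R_\lambda h)$ extends to an entire function.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\|f_r\|_{L^1_w}\leq Cr$, so the bound on $\hat f_r$ follows from \eqref{mono}. Let $S$ be the operator induced on $A^p/I$ by convolution with $f_r$; then $\|S\|\leq Cr$. As $I$ is an ideal containing $f$, the operator $-S$ is induced by convolution with $f-f_r$. Hence Lemma \ref{lem-alg} $(i)$ gives
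$$
\|S^2\|\leq Ce^{-\psi(r)/2}.
$$
Let $q_\lambda$ vanish outside $[-r,r]$ and set
$$
q_\lambda(x):=-i\int_x^{\pm r}f(s)e^{-i\lambda(s-x)}ds,\qquad0<\pm x<r.
$$
Then $\hat q_\lambda(\xi)=(\hat f_r(\lambda)-\hat f_r(\xi))/(\lambda-\xi)$ and, by \eqref{mono}, $\|q_\lambda\|_{L^1_w}\leq Cr^2$ in the strip. The operator $Q_\lambda$ induced by convolution with $q_\lambda$ is an entire function of $\lambda$. For non-real $\lambda$, it satisfies $(\hat f_r(\lambda)-S)\widetilde R_\lambda=Q_\lambda$. If $r$ is large and $|\hat f_r(\lambda)|\geq e^{-\psi(r)/5}$, then $|\hat f_r(\lambda)|^2\geq2\|S^2\|$, and so
\begin{equation}\label{continuation}
\widetilde R_\lambda=\big(\hat f_r(\lambda)^2-S^2\big)^{-1}\big(\hat f_r(\lambda)+S\big)Q_\lambda.
\end{equation}
The norm of the right-hand side is at most $Cr^3e^{2\psi(r)/5}$. In view of $(\omega.3)$, this proves $(i)$.

We turn to $(ii)$. If $d_I(\xi_0)=0$, choose $f\in I$ with $\hat f(\xi_0)\neq0$. Then \eqref{continuation}, with $r$ large, continues $\widetilde R_\lambda$ analytically across $\RR$ near $\xi_0$.

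Assume now that $m:=d_I(\xi_0)\geq1$, and choose $f\in I$ with $\ord_{\xi_0}\hat f=m$. Let $|\lambda-\xi_0|=e^{-\psi(r)/(6m)}$; for large $r$, this is less than $1/r$. By \eqref{tails}, the derivatives of $\hat f_r$ and $\hat f$ at $\xi_0$ of order at most $m$ differ by $O(e^{-\omega(r)/2})$. Also, $\hat f_r^{(m+1)}$ is bounded in $|\im\lambda|\leq1/r$, uniformly in $r$. Taylor's formula gives $|\hat f_r(\lambda)|\geq C^{-1}e^{-\psi(r)/6}\geq e^{-\psi(r)/5}$ for large $r$. By $(i)$, $\|\widetilde R_\lambda\|\leq|\lambda-\xi_0|^{-6m}$ near $\xi_0$, so $\xi_0$ is at worst a pole of $\widetilde R_\lambda$.

For $u\in A^p$ and $j\geq0$, let $\ell_j(u)$ be the coefficient of $(\lambda-\xi_0)^{-j-1}$ in the Laurent expansion of $\ell(R_\lambda u)$ at $\xi_0$. The functionals $\ell_j$ are continuous, they vanish on $I$, and they are zero for large $j$. The identity $R_\lambda(\lambda-D)u=u$ gives $\ell_{j+1}(u)=\ell_j((D-\xi_0)u)$ for $u\in\mathcal C_c^\infty(\RR)$. Thus each $\ell_j$ is a distributional solution of an ordinary differential equation, which shows that $\ell_j(u)=\sum_{k=0}^sc_k\hat u^{(k)}(\xi_0)$. If $\ell_j\neq0$, we may take $c_s\neq0$, and then $s<m$. Indeed, otherwise $\ell_j(f*v)\neq0$ for any $v\in\mathcal C_c^\infty(\RR)$ with $\ord_{\xi_0}\hat v=s-m$. Hence $\ell_j(h)=0$ for all $j$.
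\end{proof}

\begin{lemma}\label{lem-cusp}
Let $a\in\RR$ and let $h\in J_a$ be continuous with $hw$ bounded. Then
$$
\|R_{\xi\pm i\delta_r}h\|\leq Cr^2,\qquad\text{for all }r\geq1\text{ and }\xi\geq\re\zeta(r)-a.
$$
\end{lemma}

\begin{proof}
After a modulation, we may assume that $a=0$. The isometry $h\mapsto\overline{\check h}$ conjugates Fourier transforms, so it preserves $J_0$ by Proposition \ref{prop-hardy}, and it interchanges $R_\lambda$ and $R_{\bar\lambda}$. It is therefore enough to consider $\lambda=\xi-i\delta_r$. The function $\gamma:=\check he^\Phi\in H^p$ is bounded and continuous on $\overline{\CC_+}$. Put
$$
v(z):=\re(i\lambda z-\Phi(z))=\delta_rx-\xi y-P(z),\qquad G(x):=\int_{-\infty}^x\gamma(s)e^{i\lambda s-\Phi(s)}ds.
$$
By \eqref{resolvent}, $w(x)|R_\lambda h(-x)|=e^{-v(x)}|G(x)|$ for $x\in\RR$. On the real line $v(x)=\delta_rx-\omega(x)$. Hence $v'\geq1/r$ outside $[0,r]$, and $v(s)\leq v(x)+1$ for $0\leq x\leq s\leq r$. In particular,
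$$
e^{-v(x)}|G(x)|\leq\int_{-\infty}^x|\gamma(s)|e^{-(x-s)/r}ds,\qquad x\leq0.
$$
On the semicircle $|z|=r$, we have $x\leq r$, and Lemma \ref{lem-outer} $(iii)$ gives
$$
v(z)-v(r)\leq(x-r)\omega'(r)-y\re\zeta(r)-P(z)+\omega(r)\leq0.
$$
Replacing $[-r,r]$ by this semicircle in the integral that defines $G(r)$, we obtain $|G(r)|\leq Cre^{v(r)}$. Writing $G(x)=G(r)+\int_r^x$, we deduce that $e^{-v(x)}|G(x)|\leq Cr$ for $0\leq x\leq r$, and that
$$
e^{-v(x)}|G(x)|\leq Cre^{-(x-r)/r}+\int_r^x|\gamma(s)|e^{-(x-s)/r}ds,\qquad x\geq r.
$$
These three estimates and Young's inequality yield $\|e^{-v}G\|_{L^p}\leq Cr^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inclusion $I\subseteq X(d_I,a_+(I),a_-(I))$ is trivial. We divide the proof of the opposite inclusion in five steps.

STEP 1: Reduction to the vanishing of an entire function.

The set $I_0:=\{u\in A^p\,|\,u*g\in I\}$ is an invariant subspace of $A^p$. Since $I*g\subseteq I_0$ and $I_0*g\subseteq I$, it has the same data as $I$. By Lemma \ref{lem-gauss}, $f\in X$ belongs to $I$ if and only if $f*g\in I_0$. Hence we may assume that $X=A^p$.

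Let $h\in A^p(d_I,a_+(I),a_-(I))$. Replacing $h$ by $h*g$, we may assume that $h$ is continuous and $hw$ is bounded. Let $\ell\in(A^p)'$ vanish on $I$. By Lemma \ref{lem-gauss}, it suffices to show that $\ell(h*g)=0$. The function $K(\lambda):=\ell(R_\lambda h)$ is entire by Lemma \ref{lem-quot}, and \eqref{trivial} gives
\begin{equation}\label{Ktriv}
|K(\lambda)|\leq Cre^{\psi(r)},\qquad|\im\lambda|\geq\delta_r.
\end{equation}
Let $\Gamma_\pm$ be the positively oriented boundary of the half-strip $\{\pm\re\lambda>0,\ |\im\lambda|<1\}$, and define the entire functions
$$
k_\pm(z):=\frac1{2\pi i}\int_{\Gamma_\pm}K(\lambda)e^{-\lambda^2+i\lambda z}d\lambda.
$$
Cauchy's formula shows that $\frac1{2\pi i}\int_{\Gamma_++\Gamma_-}e^{-\lambda^2}R_\lambda h\,d\lambda$ has Fourier transform $e^{-\xi^2}\hat h(\xi)$. Thus $k_+(0)+k_-(0)=\ell(h*g)$. We are going to prove that $k_+=0$; the same argument applied to $\check I$ and $\check h$ gives $k_-=0$. Set $a:=a_+(I)$.

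By \eqref{Ktriv}, we may replace $\Gamma_+$ by any contour made of a half-line on $\im\lambda=c>0$ coming from $+\infty$, a rectifiable arc, and a half-line on $\im\lambda=-c$ going to $+\infty$. For real $t$ with $|t|\geq1$, take $c=\delta_{|t|}$ and let the arc be a segment of the imaginary axis. Since $\psi(t)+|t|\delta_{|t|}=\omega(t)+1$, we obtain
\begin{equation}\label{kreal}
|k_+(t)|\leq C|t+i|w(t),\qquad t\in\RR.
\end{equation}

STEP 2: For every $b>a$, there are $\xi_j\to\infty$ and positive $\eta_j\to0$ such that, with $s_j$ defined by $\kappa(s_j)=\xi_j+b$,
\begin{equation}\label{rectangle}
|K(\lambda)|\leq e^{31s_j},\qquad\text{if }|\im\lambda|\geq\eta_j\ \text{ or }\ 0\leq\re\lambda\leq\xi_j-\eta_j.
\end{equation}

Pick $f\in I$ with $\tau_+(f)<b$. There are $\xi_j\to\infty$ such that $|\hat f(\xi_j)|\geq e^{-s_j}$. Choose $r=r_j$ with $\psi(r)=30s_j$ and put $\eta_j:=\delta_r$. By $(\omega.3)$, $\log r=o(s_j)$. Thus, for large $j$, \eqref{Ktriv} gives \eqref{rectangle} when $|\im\lambda|\geq\eta_j$. Furthermore, \eqref{tails} gives $|\hat f_r(\xi_j)|\geq e^{-s_j}/2$.

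Consider the open square with centre $\xi_j$ and sides of length $2\eta_j$ parallel to the axes. Let $V$ be the component containing $\xi_j$ of the part of this square where $|\hat f_r|>e^{-6s_j}$. We claim that $\overline V$ meets the top side when $j$ is large. Suppose it does not, and let $\mathfrak h$ be the harmonic measure of the top side in the square. Then $\log|\hat f_r|\leq\log(Cr)-6s_j\mathfrak h$ on $\partial V$, and hence in $V$. Since $\mathfrak h(\xi_j)=1/4$, we get $-s_j-\log2\leq\log(Cr)-3s_j/2$, which is false for large $j$. In the same way, $\overline V$ meets the bottom side.

The continuum $\overline V$ therefore separates the two ends of the strip $|\im\lambda|<\eta_j$. By Lemma \ref{lem-quot} $(i)$ and continuity, $|K|\leq Ce^{30s_j}$ on $\overline V$. Moreover, $K$ is bounded on the imaginary axis. The maximum principle, applied to the part of the strip between this axis and $\overline V$, completes the proof of \eqref{rectangle}.

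STEP 3: If $a=-\infty$, then $k_+=0$. Otherwise,
\begin{equation}\label{kupper}
|k_+(z)|\leq C|z+i|e^{P(z)+ay},\qquad z\in\overline{\CC_+}.
\end{equation}

Let $b>a$. We replace $\Gamma_+$ by the boundary of $\{\re\lambda>\xi_j-\eta_j,\ |\im\lambda|<\eta_j\}$. Then \eqref{rectangle} gives
$$
|k_+(z)|\leq C\exp(31s_j-y\xi_j+2\eta_j|z|),\qquad z\in\overline{\CC_+}.
$$
Put $\rho_j:=s_j/\eps(s_j)$. Then $s_j=o(\rho_j)$ and, by \eqref{kappa}, $\kappa(\rho_j)=\xi_j+b+o(1)$. Consider
$$
F_b(z):=(z+i)^{-1}k_+(z)e^{-\Phi(z)+ibz}.
$$
On $|z|=\rho_j$, Lemma \ref{lem-outer} $(ii)$ yields
$$
\log|F_b(z)|\leq C+31s_j+2\eta_j\rho_j+y\big(\kappa(\rho_j)-\xi_j-b\big)+Cy\eps(\rho_j)=o(\rho_j).
$$
By \eqref{kreal} and (PL), $|F_b|\leq C$ in $\CC_+$, with $C$ independent of $b$. Letting $b\downarrow a$ proves the claim. From now on $a$ is finite, so that $h\in J_a$.

STEP 4: Let $\zeta_1(z):=\zeta(z)-a-i/z$. There is $r_0\geq4$ such that
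\begin{equation}\label{Kpoly}
|K(\zeta_1(z))|\leq C|z|^2,\qquad z\in\overline{\CC_+},\ |z|\geq r_0.
\end{equation}

By \eqref{poisson}, $\zeta_1(\pm r)=\re\zeta(r)-a\mp i\delta_r$. Hence, for real $z$, \eqref{Kpoly} follows from Lemma \ref{lem-cusp}. By (PL), it remains to show that $\log^+|K(\zeta_1(z))|=o(r)$ on $|z|=r$ along some sequence $r\to\infty$. In view of Lemma \ref{lem-outer} $(i)$, we can fix $r_0$ so that $\re\zeta_1(z)\geq1$ and $|\im\zeta_1(z)|\leq1/2$ when $|z|\geq r_0$.

By \eqref{kupper} and Lemma \ref{lem-outer} $(ii)$, the function $L(\lambda):=\int_0^\infty k_+(iy)e^{\lambda y}dy$ is entire. For $\re\lambda<0$, Fubini's theorem gives
$$
L(\lambda)=\frac1{2\pi i}\int_{\Gamma_+}\frac{K(\nu)e^{-\nu^2}}{\nu-\lambda}\,d\nu.
$$
Continuing across $\Gamma_+$, we see that inside the half-strip this integral equals $L(\lambda)+K(\lambda)e^{-\lambda^2}$. Consequently,
\begin{equation}\label{KL}
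|K(\lambda)|\leq e^{|\lambda|^2}(C+|L(\lambda)|),\qquad\re\lambda\geq1,\ |\im\lambda|\leq1/2.
\end{equation}
By Lemma \ref{lem-outer}, there is $C_0>0$ such that, for $|z|=r\geq1$ and $t\geq1$,
$$
\re\zeta_1(z)+a\leq\kappa(r)+C_0\eps(r),\qquad P(it)\leq-t\kappa(t)+C_0\omega(t).
$$
Fix $N$ with $\log N\geq2\pi(2C_0+1)$. There are arbitrarily large $r$ such that $\eps(Nr)\geq\eps(r)/2$, since otherwise $\int_1^\infty\eps(t)dt/t<\infty$, contrary to $(\omega.4)$. For such $r$,
$$
\kappa(Nr)-\kappa(r)\geq\pi^{-1}\eps(Nr)\log N\geq(2C_0+1)\eps(r).
$$
Let $\lambda=\zeta_1(z)$ with $|z|=r$. For $t\geq1$, \eqref{kupper} gives $|k_+(it)e^{\lambda t}|\leq Cte^{E(t)}$, where
$$
E(t):=t(\kappa(r)-\kappa(t))+C_0t\eps(r)+C_0\omega(t).
$$
If $t\geq Nr$, then $E(t)\leq-t\eps(r)$. If $1\leq t\leq Nr$, then $t(\kappa(r)-\kappa(t))\leq\omega(r)$, and so $E(t)\leq(1+2C_0N)\omega(r)$. Since $|\lambda|=O(\log r)$ and $1/\eps(r)=O(r)$, we infer $\log^+|L(\lambda)|=O(\omega(r))$. Together with \eqref{KL}, this gives $\log^+|K(\lambda)|=o(r)$, as required.

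STEP 5: $k_+=0$.

Let $r\geq r_0$. We replace $\Gamma_+$ by the arc $\zeta_1(re^{i\theta})$, $\pi\geq\theta\geq0$, together with the two horizontal half-lines that join its endpoints to $+\infty$. By Lemma \ref{lem-outer} $(i)$, the length of the arc is bounded independently of $r$. On the whole contour, $|K|\leq Cr^2$, by \eqref{Kpoly} and Lemma \ref{lem-cusp}. The harmonic measure of $[-\sqrt r,\sqrt r]$ in $\CC_+$ is $O(r^{-1/2})$ at the points $|z|=r$. Hence \eqref{poisson} shows that $|\im\lambda|\leq\omega'(\sqrt r)+Cr^{-1/2}$ on the contour. Taking $r=t^4$, we obtain
$$
\log|k_+(t)|\leq C+8\log t+t\omega'(t^2),\qquad\text{for large }t>0.
$$
As $\omega(t)\geq t\omega'(t)$, it follows that
$$
\int_1^\infty\frac{\omega(t)-\log|k_+(t)|}{t^2}\,dt\geq\int_1^\infty\frac{\omega'(t)-\omega'(t^2)}t\,dt-C.
$$
By Tonelli's theorem and $(\omega.4)$,
$$
\int_1^\infty\frac{\omega'(t)-\omega'(t^2)}t\,dt=\frac12\int_1^\infty(-\omega''(s))\log s\,ds=\frac12\int_1^\infty\frac{\omega'(t)}t\,dt=\infty.
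$$
By STEP 3, the function $(z+i)^{-1}k_+(z)e^{-\Phi(z)+iaz}$ belongs to $H^\infty$, and we have just shown that its logarithmic integral diverges. Hence $k_+=0$, which completes the proof.
\end{proof}

\section{Zero sets and amalgam spaces}

\subsection{The data of invariant subspaces}

In this subsection, we study which triples $(d,a_+,a_-)$ are the data of an invariant subspace. Given a divisor $d$, let $0\leq\lambda^\pm_1\leq\lambda^\pm_2\leq\ldots$ list the points $\lambda\geq0$, each repeated $d(\pm\lambda)$ times. Let $n_\pm(\xi)$ be the number of $\lambda_k^\pm$ in $[0,\xi]$. Set
$$
\alpha_\pm(d):=\limsup_{\xi\to\infty}\big(\kappa(n_\pm(\xi))-\xi\big),\qquad
\beta_\pm(d):=\inf\Big\{b\in\RR\,\Big|\,\sum_{\lambda^\pm_k>-b}\frac1{\kappa^{-1}(\lambda_k^\pm+b)}<\infty\Big\}.
$$
These numbers equal $-\infty$ when the corresponding sequence is finite.

\begin{theorem}\label{thm-data}
Let $X$ be of type $(p,w)$, let $d$ be a divisor and let $a_\pm\in[-\infty,\infty)$.
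\begin{itemize}
\item[$(i)$] If $X(d,a_+,a_-)$ contains a non-zero function $f$, then $\tau_\pm(f)\geq\alpha_\pm(d)$.
\item[$(ii)$] If $a_\pm\geq\beta_\pm(d)$, then $X(d,a_+,a_-)$ is non-zero and its data are $(d,a_+,a_-)$.
\item[$(iii)$] If $\omega(t)=o(t/\log\log t)$, then $(d,a_+,a_-)\mapsto X(d,a_+,a_-)$ is a bijection from the set of triples with $\alpha_\pm(d)\leq a_\pm<\infty$ onto the set of non-zero invariant subspaces of $X$.
\end{itemize}
\end{theorem}

\begin{proof}
We first address $(i)$, where it suffices to treat the sign $+$. After replacing $f$ by $f*g*g$, we may assume that $f\in A^p$ and that $f$, $f'$ and $f''$ are $O(1/w)$. Estimating the $L^1$-norms of $x^mf$ and $(x^mf)''$, we get
\begin{equation}\label{derivs}
\|\hat f^{(m)}\|_{L^\infty}\leq C\mu_{m+2},\qquad\|\hat f^{(m)}\|_{L^1}\leq C(m+1)^2\mu_{m+2},\qquad m\in\NN.
\end{equation}
Let $b<\alpha_+(d)$ and put $\rho(\xi):=\kappa^{-1}(\xi+b)$. By \eqref{kappa}, $\rho(\xi-1)\leq\rho(\xi)/2$ for large $\xi$. Hence there are arbitrarily large $\xi$ such that $\hat f$ has $N\geq\rho(\xi)/3$ zeros in $[\xi-1,\xi]$, counted with multiplicities. Otherwise we would have $n_+(\xi)\leq\frac23\rho(\xi)+C$, contrary to the choice of $b$.

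For such $\xi$, put $c:=e^{-5}/4$, $r:=cN$ and $n:=\lfloor r\omega'(r)\rfloor-2$. Then $n\to\infty$ and $n=o(N)$. Some $n$ of the zeros lie in an interval of length at most $2n/N$; let $\xi'$ be one of them. We apply Rolle's theorem and the error formula for Hermite interpolation to the real and imaginary parts of $\hat f^{(k)}$. With \eqref{derivs} and \eqref{moments}, this gives, for $k\leq n/2$,
$$
|\hat f^{(k)}(\xi')|\leq C\mu_{n+2}\frac{(2n/N)^{n-k}}{(n-k)!}\leq C\mu_{k+2}\frac{(2cn)^{n-k}}{(n-k)!}\leq C\mu_{k+2}(4ec)^{n-k}\leq C\mu_{k+2}e^{-2n}.
$$
Let $f^\sharp(x):=\frac1{2\pi}\int_{-\infty}^{\xi'}\hat f(s)e^{ixs}ds$; clearly $|f^\sharp|\leq C$. For large $|x|$, let $t\in(0,|x|]$ be given by $\omega(t)=\min\{\omega(x),n/2\}$, and put $m:=\lfloor t\omega'(t)\rfloor-2\leq n/2$. We integrate by parts $m$ times and use \eqref{derivs} and \eqref{moments} to obtain
$$
|f^\sharp(x)|\leq\sum_{k<m}\frac{|\hat f^{(k)}(\xi')|}{t^{k+1}}+\frac{\|\hat f^{(m)}\|_{L^1}}{t^m}\leq Ct^2e^{-2n}+\frac{Ct^5}{w(t)}\leq C|x|^5e^{-\min\{\omega(x),n/2\}}.
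$$
By Lemma \ref{lem-kappa}, $\kappa(n/2)=\kappa(N)+o(1)\geq\xi'+b-o(1)$. Now Lemma \ref{lem-limit} shows that $f\in J_{b'}$ for every $b'<b$, and $(i)$ follows.

To prove $(ii)$, let $\xi(y):=\zeta(iy)$ for $y>0$; this function is real. Its derivative is $\partial_x^2P(iy)$, which by \eqref{poisson} is the Poisson integral of the distributional derivative of $\omega'$. That derivative has mass $2\omega'(0+)=-2\int_0^\infty\omega''(t)dt$ at the origin, and so
\begin{equation}\label{xiprime}
y\xi'(y)=\frac2\pi\int_0^\infty\frac{t^2}{t^2+y^2}(-\omega''(t))dt,\qquad\frac{\omega'(y)}\pi\leq y\xi'(y)\leq\frac{2\omega'(0+)}\pi.
\end{equation}
Hence $\xi$ is an increasing analytic diffeomorphism of $(0,\infty)$ onto $\RR$. Moreover, $\xi(y)=\kappa(y)+o(1)$ as $y\to\infty$, and $\log(1/y)=O(|\xi(y)|)$ as $y\to0$.

Put $\Psi(z):=\Phi(z)-iz\zeta(z)$, so that $\re\Psi=P+y\re\zeta+x\im\zeta$. By \eqref{poisson}, $\zeta(z)=O(\log(2/y))$ for $|z|\leq1$. Thus $\re\Psi$ is continuous on $\overline{\CC_+}$, and it equals $\psi$ on $\RR$. By Lemma \ref{lem-outer}, it is $O(\omega(|z|))$ at infinity. Now (PL) gives $|e^{-\Psi}|\leq1$. Since $\frac d{dy}\re\Psi(iy)=y\xi'(y)$, we also have $\re\Psi(iy)\geq\omega(y)/\pi$.

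Let $b>\beta_+(d)$ and define $y_k$ by $\xi(y_k)=\lambda_k^++b$. Then $\sum_k1/y_k<\infty$. Let $B$ be the Blaschke product with zeros $iy_k$, and set
$$
F(z):=\frac{B(z)e^{-\Psi(z)}}{(z+i)^2},\qquad f_0(x):=\int_0^\infty F(iy)e^{i\xi(y)x}dy,\quad x\in\RR.
$$
For fixed $x$, the function $F(z)e^{i\zeta(z)x}$ is $O(|z+i|^{-2})$ in $\CC_+$, since $\im\zeta$ is bounded. We rotate the path of integration to the positive real axis if $x<0$, and to the negative one if $x\geq0$. By \eqref{tangent},
$$
|f_0(x)|\leq\int_0^\infty\frac{e^{-\psi(s)-|x|\omega'(s)}}{1+s^2}\,ds\leq\frac\pi{2w(x)}.
$$
Fourier inversion gives $\hat f_0(\xi(y))=2\pi F(iy)/\xi'(y)$, so the zeros of $\hat f_0$ are exactly the points $\lambda_k^++b$. In view of \eqref{xiprime},
$$
\log|\hat f_0(\xi(y))|^{-1}=\re\Psi(iy)-\log|B(iy)|+O(\log y),\qquad y\to\infty.
$$
This is at least $\omega(y)/4$ for all large $y$, and at most $y$ along a sequence. Hence $\tau_+(f_0)=0$ by Lemma \ref{lem-kappa}. As $y\to0$, we have $|\hat f_0(\xi(y))|\geq y/C$; that is, $\log|\hat f_0(\xi)|=O(|\xi|)$ as $\xi\to-\infty$. Consequently, $f_+:=M_bf_0$ is $O(1/w)$, it has $\tau_+(f_+)=b$, and the zeros of $\hat f_+$ are given by $d\mathbf 1_{[0,\infty)}$.

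To get $f_+\in A^p$, we carry out this construction for the admissible function $\omega(t)+2\log(1+t)$. This changes $\kappa$ by $c'+o(1)$ for a constant $c'$, and hence shifts both $\tau_+$ and $\beta_+$ by $c'$. By reflection, there is a similar function $f_-$ for $d\mathbf 1_{(-\infty,0)}$. In view of Remark \ref{rem-tau}, we have shown that for any real $b_\pm>\beta_\pm(d)$ there is $f=f_+*f_-*g\in X$ with $\ord_\xi\hat f=d(\xi)$ for all $\xi$ and $\tau_\pm(f)=b_\pm$. Letting $b_\pm\downarrow a_\pm$ proves $(ii)$.

It remains to prove $(iii)$. Under its hypothesis, \eqref{kappa} gives $\kappa(k\log^2k)-\kappa(k)\to0$. If $b>\alpha_\pm(d)$, it follows that $\kappa^{-1}(\lambda_k^\pm+b)\geq k\log^2k$ for large $k$. Thus $\beta_\pm(d)\leq\alpha_\pm(d)$, and $(iii)$ follows from $(i)$, $(ii)$ and Theorem \ref{main}.
\end{proof}

The case $d=0$ gives Wiener's Tauberian theorem for every admissible weight.

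\begin{corollary}\label{cor-wiener}
Let $X$ be of type $(p,w)$. The invariant subspaces of $X$ whose Fourier transforms have no common zero are the spaces $X(0,a_+,a_-)$, $a_\pm\in[-\infty,\infty)$, and these are pairwise distinct. The translates of the elements of a set $\mathcal G\subseteq X$ span a dense subspace if and only if the functions $\hat f$, $f\in\mathcal G$, have no common zero and
$$
\inf_{f\in\mathcal G}\tau_+(f)=\inf_{f\in\mathcal G}\tau_-(f)=-\infty.
$$
\end{corollary}

\begin{proof}
The first claim follows from Theorem \ref{main} and Theorem \ref{thm-data} $(ii)$, since $\beta_\pm(0)=-\infty$. For the second, note that the spaces $X(d,a_+,a_-)$ are closed and invariant. Hence the data of the invariant subspace generated by $\mathcal G$ can be computed from $\mathcal G$.
\end{proof}

\begin{remark}
Let $w$ be equivalent to $e^{|x|/\log(e+|x|)}$. Then $\kappa(r)=\frac2\pi\log\log r+c+o(1)$ for a constant $c$. The non-zero closed ideals of $L^1_w(\RR)$ are in one-to-one correspondence with the triples $(d,\theta_+,\theta_-)$ such that
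$$
\limsup_{\xi\to\infty}e^{-\pi\xi/2}\log^+n_\pm(\xi)\leq\theta_\pm<\infty.
$$
The ideal attached to a triple consists of all $f$ for which $\hat f$ vanishes on $d$ and
$$
\liminf_{\xi\to\infty}e^{-\pi\xi/2}\log^+\log^+|\hat f(\pm\xi)|^{-1}\geq\theta_\pm.
$$
For faster weights, such as $\omega(t)=t/\log\log t$, Theorem \ref{main} and Corollary \ref{cor-wiener} still apply. However, Theorem \ref{thm-data} then leaves open which $a_\pm$ between $\alpha_\pm(d)$ and $\beta_\pm(d)$ occur.
\end{remark}

\subsection{Amalgam spaces}

Let $E$ be a TMIB space and let $\eta$ be a weight with $\eta(x+t)\leq C\eta(x)e^{C|t|}$. Let $E_{\operatorname{loc}}$ be the space of all $f\in\SSS_0'$ such that $f\varphi\in E$ for every $\varphi\in\SSS_0$. Following \cite{DP}, the amalgam space $W(E,L^q_\eta)$ consists of the $f\in E_{\operatorname{loc}}$ for which $x\mapsto\|fT_x\chi\|_E$ belongs to $L^q_\eta(\RR)$, and $W(E,\mathcal C_{\eta,0})$ is defined likewise. We use the following results from \cite[Propositions 3.12 and 4.1, and the proof of Theorem 3.15]{DP}. These spaces do not depend on the window $\chi\in\SSS_0\setminus\{0\}$, and they are TMIB spaces if $q<\infty$ or the global component is $\mathcal C_{\eta,0}$. Multiplication by an element of $\SSS_0$ maps them continuously into $E$, and maps $E$ continuously into them.

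\begin{proposition}\label{prop-amalgam}
Let $w$ be admissible and $1\leq p\leq\infty$. The following spaces are of type $(p,w)$:
\begin{itemize}
\item[$(i)$] $W(E,A^p)$, where $E$ is any TMIB space with $\sup_{t}\|T_t\|_{E\to E}<\infty$;
\item[$(ii)$] $\mathcal F^{-1}W(\mathcal FA^p,L^q_\eta)$, $1\leq q<\infty$, and $\mathcal F^{-1}W(\mathcal FA^p,\mathcal C_{\eta,0})$, where $\eta$ is any weight as above.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\hat g\in\SSS_0$, part $(ii)$ is a restatement of the multiplication properties just recalled.

For $(i)$, take the window $\chi:=\sqrt g$. If $f\in W(E,A^p)$, then
$$
|f*g(x)|=|\langle fT_x\chi,T_x\chi\rangle|\leq\|fT_x\chi\|_E\|T_x\chi\|_{E'}\leq C\|fT_x\chi\|_E,
$$
so convolution with $g$ maps $W(E,A^p)$ continuously into $A^p$. Conversely, let $u\in A^p\subseteq L^1(\RR)$. For $\varphi\in\SSS_0$, we have $\|\varphi T_sg\|_E\leq C\int\hat g(\xi)\|M_\xi\varphi\|_Ed\xi$ uniformly in $s$, and thus $u*g\in E_{\operatorname{loc}}$. The product $T_sg\,T_x\chi$ is $e^{-(x-s)^2/12}$ times a translate of a fixed Gaussian. Therefore
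$$
\|(u*g)T_x\chi\|_E\leq C\int_\RR|u(s)|e^{-(x-s)^2/12}ds,
$$
and the right-hand side belongs to $A^p$ with norm at most $C\|u\|$.
\end{proof}

Theorems \ref{main} and \ref{thm-data} and Corollary \ref{cor-wiener} thus describe the invariant subspaces of $W(E,A^p)$, and the description does not depend on the local component. Part $(ii)$ answers the localisation question from the introduction.

\begin{corollary}
Let $w$ be admissible, let $1\leq p\leq\infty$, and let $Y$ be $W(\mathcal FA^p,L^q_\eta)$ with $1\leq q<\infty$, or $W(\mathcal FA^p,\mathcal C_{\eta,0})$. Every non-zero closed modulation invariant subspace of $Y$ consists of all $F\in Y$ such that
$$
\ord_\xi F\geq d(\xi),\ \ \xi\in\RR,\qquad\text{and}\qquad\liminf_{\xi\to+\infty}\Big(\kappa\big(\log^+|F(\pm\xi)|^{-1}\big)-\xi\Big)\geq a_\pm,
$$
for some divisor $d$ and some $a_\pm\in[-\infty,\infty)$.
\end{corollary}

\begin{proof}
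The Fourier transform interchanges translations and modulations, so the claim is Theorem \ref{main} for $X=\mathcal F^{-1}Y$.
\end{proof}

\end{document}
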